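\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The adiabatic approximation for a piston in an interacting gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the equations of the adiabatic piston from Newton's laws, for a gas of $N\to\infty$ particles with a short range repulsive force. The dynamics is deterministic, no ergodic property of the $N$-body flow is assumed, and the time scale of the piston may exceed the mean free time by an arbitrary factor. The result holds for a rarefied gas in chambers whose one-particle billiard is ergodic, and for a dilute gas with any mean free path in conical chambers.
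\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Physical framework for the piston problem}

A closed vessel is cut into two chambers by a heavy piston, which slides without friction and has no internal structure. Each chamber contains a monatomic gas, initially at thermal equilibrium. The two pressures and the two temperatures may differ. If the piston is slow, thermodynamics predicts that each gas stays at equilibrium and keeps its entropy. Its pressure and volume then obey the \emph{adiabatic law}
\begin{equation}\label{law}
P\,\cV^{5/3}=\text{constant},
\end{equation}
and the piston oscillates under the two pressure forces. To obtain this from mechanics is the first half of the adiabatic piston problem; see \cite{GP,Lieb}. The second half, which is not treated here, concerns the much slower leak of heat through the fluctuations of the piston.

\bigskip

The known derivations concern ideal gases. Sinai \cite{Sinai} treated finitely many particles in a box. Neishtadt and Sinai \cite{NS} found the averaged equations by the method of Anosov and Kasuga \cite{Anosov,Kasuga}. Wright \cite{Wright} proved their validity in dimensions two and three, for a fixed number of non-interacting particles in chambers with an ergodic billiard flow. Chernov, Lebowitz and Sinai \cite{CLS} let the number of particles grow, again without interaction, for a piston much lighter than the gas and over a few crossing times. Continuum models are studied in \cite{FMNT}.

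For interacting particles, the averaging method requires the flow of the whole gas to be ergodic on its energy surfaces. This is not known for a gas in a vessel, and it can fail for smooth repulsive forces \cite{RT}. The derivations of the Boltzmann equation \cite{Lanford,DHM} do not fill the gap: they have no free wall, and they limit the number of mean free times in terms of $N$.

\bigskip

\emph{The purpose of this paper is to derive \eqref{law}, and the motion of the piston, for a large number of interacting particles, with no ergodic hypothesis on their joint motion.} To our knowledge no such result was available.

The method comes from the work of Bardos, Golse, Nguyen and Sentis \cite{BGNS} on light electrons and heavy ions. They describe the light species by a Maxwellian with a single temperature, and measure the distance to it by a functional of Arnold's type, made of entropy and energy. They also show that, in the reduced problem, the energy constraint which fixes the temperature amounts to the constancy of the entropy of the light species. We read this last fact in the opposite direction. We \emph{define} the temperature by the constancy of the entropy. By Liouville's theorem, Arnold's functional then reduces to the energy divided by this temperature, and it controls the energy of any small group of particles. This leads to a Gronwall inequality on the time scale of the piston, in which the dynamics of the gas has to be analyzed only over bounded time intervals.

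Closing a Gronwall inequality on a relative entropy by large deviation bounds at equilibrium is an idea of Yau \cite{Yau}, used in \cite{OVY} for Hamiltonian systems with noise. The comparison of one particle with the frozen billiard is as in \cite{Anosov,Wright}. The additional ingredient is a bound on the number of collisions in the presence of the recoil of the piston (Section \ref{sec-enc}).

\subsection{The non-dimensional form}

The piston is the plane $\{x^1=Q\}$ in $\RR^3$. Its position $Q$ is kept in a compact interval $J$ by two elastic stops. For $q\in J$ the chambers are
$$
\Omega_1(q)=D_1\cap\{x^1<q\},\qquad \Omega_2(q)=D_2\cap\{x^1>q\},
$$
where $D_1,D_2$ are bounded domains with piecewise smooth boundary. We call $\partial D_k$ the fixed walls, and write $\cV_k(q)$ for the volume of $\Omega_k(q)$. Each chamber is of one of the following two types.
\begin{itemize}
\item[(E)] $D_k$ coincides with a straight cylinder $\RR\times\Sigma_k$ for $x^1$ in a neighborhood of $J$. For every $q\in J$, the billiard flow of \emph{one} particle on $\Omega_k(q)\times\mathbb{S}^2$ is ergodic.
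\item[(C)] The chamber is a cone: $\Omega_k(q)=\{a_k+r(q-a_k^1)(1,y):\ 0<r<1,\ y\in\Sigma_k\}$, with an apex $a_k$ such that $a_k^1\notin J$.
\end{itemize}
Here $\Sigma_k$ is a bounded planar domain with piecewise smooth boundary.

Chamber $k$ contains $N_k=n_kN$ particles of unit mass, where $n_1,n_2$ are fixed positive integers. We set $n=n_1+n_2$. Two particles of the same chamber interact through the potential $\varphi((x_i-x_j)/d)$. We assume that $\varphi\ge0$ is radial, of class $C^2$ away from $0$, zero for $|x|\ge1$, bounded below by a positive constant near $0$, and that
\begin{equation}\label{phi}
|x|\,|\nabla\varphi(x)|\le C(1+\varphi(x)).
\end{equation}
At the origin, $\varphi$ is either $C^2$ or tends to $+\infty$. Any core $|x|^{-p}$, $p>0$, is allowed.

Denote the time by $s$. Between reflections,
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=\sum_{j\ne i}F_{ij},\qquad F_{ij}=-\frac1d\nabla\varphi\Big(\frac{x_i-x_j}{d}\Big),\qquad \dot Q=V,\qquad \dot V=0.
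\end{equation}
Reflections on the fixed walls are specular. The piston has mass $M$, and its collision with a particle changes only $V$ and $v^1$, according to
\begin{equation}\label{coll}
v^{1,+}+v^{1,-}=V^++V^-,\qquad v^{1,+}-v^{1,-}=-M(V^+-V^-).
\end{equation}
We introduce the parameters, the slow time and the slow velocity
$$
\eps=\sqrt{N/M},\qquad \alpha=Nd^2,\qquad t=\eps s,\qquad W=V/\eps,
$$
and we assume that $M$ and $d$ depend on $N\to\infty$ in such a way that
\begin{equation}\label{scaling}
\eps\to0,\qquad Nd^3\to0,\qquad\text{and}\quad \alpha\to0\ \text{ if one of the chambers is of type (E).}
\end{equation}
No other relation is imposed. In particular $\alpha/\eps$, the ratio of the time scale of the piston to the mean free time, may tend to infinity arbitrarily fast.

\subsection{Conservation properties}

The state of the system is $Z=(Q,W,(x_i,v_i)_i)$. Let $U_k$ be the potential energy in chamber $k$, let $U=U_1+U_2$, and let $E_k=\frac12\sum_{i\in k}|v_i|^2+U_k$. The total energy is
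$$
H=\tfrac12NW^2+E_1+E_2 .
$$
We use the following classical fact; see \cite{MPPP} and \cite[Chapter 6]{CFS}. For almost every initial state the motion exists for all times, with finitely many reflections on bounded intervals, all of them simple, transversal and at smooth points of the boundary. The flow preserves $H$ and the Lebesgue measure $dZ$. (Singular reflections have zero flux measure. Accumulations of reflections are excluded by Poincar\'e recurrence for the flux measure, which is finite on $\{H\le C\}$.) The same holds if some of the pair interactions are switched off.

Let $\Pi_k(s)$ be the momentum given to the piston by gas $k$ up to time $s$. Then $\Pi_1$ is nondecreasing and $\Pi_2$ is nonincreasing. With $\widehat V=(V^++V^-)/2$, and as long as the piston does not touch a stop, \eqref{coll} gives
\begin{equation}\label{work}
M\,dV=d\Pi_1+d\Pi_2,\qquad dE_k=-\widehat V\,d\Pi_k .
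\end{equation}

We also need the virial identity. In case (E), let $\chi_k(q,x)=\chi(x^1-q)e_1$, where $\chi$ is smooth, $\chi(0)=1$, and the support of $\chi$ is so small that $\chi_k$ vanishes outside the cylindrical part. In case (C), let $\chi_k(q,x)=(x-a_k)/(q-a_k^1)$. In both cases $\chi_k$ is tangent to the fixed walls, and its first component equals $1$ on the piston. Hence $\cA_k=\sum_{i\in k}\chi_k(Q,x_i)\cdot v_i$ satisfies
\begin{equation}\label{virial}
d\cA_k=S_k\,ds-d\Pi_k,
\end{equation}
where, all sums being over chamber $k$,
$$
S_k=\sum_i v_i\cdot(v_i\cdot\nabla_x)\chi_k(Q,x_i)+V\sum_i\partial_q\chi_k(Q,x_i)\cdot v_i+\sum_{i<j}\big(\chi_k(Q,x_i)-\chi_k(Q,x_j)\big)\cdot F_{ij}.
$$
Finally, we set
\begin{equation}\label{def-b}
b_k(q,x,v)=v\cdot(v\cdot\nabla_x)\chi_k(q,x)-\frac{\cV_k'(q)}{3\cV_k(q)}|v|^2 .
\end{equation}
Since $\int_{\Omega_k(q)}\nabla_x\cdot\chi_k\,dx=\cV_k'(q)$, the function $b_k$ has mean zero on $\Omega_k(q)\times\mathbb{S}^2$. In case (C) it vanishes identically.

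\subsection{The adiabatic approximation}

Fix $q_0$ in the interior of $J$, $w_0\in\RR$, and two temperatures $\theta_1^0,\theta_2^0>0$. For $q\in J$ define
\begin{equation}\label{def-theta}
\theta_k(q)=\theta_k^0\Big(\frac{\cV_k(q_0)}{\cV_k(q)}\Big)^{2/3},\qquad
\cM_{k,q}(x,v)=\frac{\mathbf 1_{\Omega_k(q)}(x)}{\cV_k(q)}\,\frac{e^{-|v|^2/2\theta_k(q)}}{(2\pi\theta_k(q))^{3/2}} .
\end{equation}
The pressures $P_k=n_k\theta_k/\cV_k$ satisfy \eqref{law}. The reduced problem is
\begin{equation}\label{reduced}
\frac{d^2\overline Q}{dt^2}=\sum_{k=1}^2P_k(\overline Q)\,\cV_k'(\overline Q),\qquad \overline Q(0)=q_0,\qquad \frac{d\overline Q}{dt}(0)=w_0 .
\end{equation}

The initial state is random, with a density $F_N$ with respect to $dZ$. Set $z_k=(2\pi e\theta_k^0)^{3/2}\cV_k(q_0)$. We call the data \emph{well prepared} if
\begin{equation}\label{wp1}
\Big(Q,W,\frac{E_1}{N_1},\frac{E_2}{N_2}\Big)(0)\to\Big(q_0,w_0,\tfrac32\theta_1^0,\tfrac32\theta_2^0\Big)\quad\text{in probability,}
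\end{equation}
and if, for every $\eta>0$,
\begin{equation}\label{wp2}
\PP\big(F_N(Z(0))>e^{\eta N}z_1^{-N_1}z_2^{-N_2}\big)\to0 .
\end{equation}
Thus the data have the energy of the equilibrium, and at least its entropy up to $o(N)$. Gibbs distributions in the two chambers are well prepared, by Lemma \ref{lem-gibbs} below.

\begin{theorem}\label{theo-main}
Let each chamber be of type {\rm(E)} or {\rm(C)}, assume \eqref{scaling}, and let the data be well prepared. Suppose that the solution of \eqref{reduced} stays in the interior of $J$ on $[0,T]$. Then, in probability,
$$
\sup_{0\le t\le T}\Big(\big|Q(t/\eps)-\overline Q(t)\big|+\big|W(t/\eps)-\overline Q{}'(t)\big|+\sum_{k=1}^2\Big|\frac{E_k(t/\eps)}{N_k}-\frac32\theta_k(\overline Q(t))\Big|\Big)\to0 .
$$
Moreover, for each $t\in[0,T]$ and each bounded continuous $\psi$ on $\RR^6$,
$$
\frac1{N_k}\sum_{i\in k}\psi\big(x_i(t/\eps),v_i(t/\eps)\big)\to\iint\psi\,\cM_{k,\overline Q(t)}\,dxdv\qquad\text{in probability.}
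$$
\end{theorem}

\begin{remark}
Equation \eqref{reduced} is Newton's equation in the strictly convex potential $\frac32\sum_kn_k\theta_k(q)$. A solution that never reaches the stops is constant or periodic, and $T$ is then arbitrary. In particular, no heat passes through the piston on this time scale, whatever the difference of temperatures.
\end{remark}

\begin{remark}
A rectangular box with a fixed ball in its interior, out of reach of the piston, is of type (E). Indeed, it unfolds to a dispersing billiard with spherical scatterers on a torus, which is ergodic \cite{SC,BCST}. Under \eqref{scaling} some condition on the shape is necessary. In an empty box, with $d$ so small that the particles do not meet, the piston acts only on $v^1$, and the exponent in \eqref{law} is $3$; cf. \cite{Sinai}. For two cones the theorem includes the hydrodynamic regime $Nd^2\to\infty$.
\end{remark}

\section{Analysis of the gas at a given position of the piston}

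In what follows $N$ is large, and $C$ denotes constants independent of $N$.

\subsection{Determination of the gas temperature}

The entropy of $\cM_{k,q}$ is $\log\big((2\pi e\theta_k(q))^{3/2}\cV_k(q)\big)$. The temperature in \eqref{def-theta} is the only one for which this equals $\log z_k$ at every $q$. Define
\begin{equation}\label{def-G}
I_k=\frac{E_k}{N\theta_k(Q)},\qquad G=I_1+I_2-\frac{3n}2,\qquad G_0=G-\sum_k\frac{U_k}{N\theta_k(Q)}\le G .
\end{equation}
Let $\nu_q$ be the law of independent particles with densities $\cM_{k,q}$. The choice of the temperature gives, for each value $Q=q$, the identity
\begin{equation}\label{identity}
z_1^{-N_1}z_2^{-N_2}\prod_idx_idv_i=e^{NG_0}\,d\nu_q .
\end{equation}

By \eqref{wp1} and \eqref{wp2}, there are a constant $C_0$, a sequence $\eta_N\to0$ and events $\cG_N$ with $\PP(\cG_N)\to1$, on which $H\le C_0N$ and $F_N(Z(0))\le e^{\eta_NN}z_1^{-N_1}z_2^{-N_2}$. Liouville's theorem yields, for every Borel set $B$ and \emph{every} $s\ge0$,
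\begin{equation}\label{liouville}
\PP\big(\cG_N\cap\{Z(s)\in B\}\big)\le e^{\eta_NN}z_1^{-N_1}z_2^{-N_2}\int_{B\cap\{H\le C_0N\}}dZ .
\end{equation}

We say that a sequence of sets $B_N$ is \emph{rare} if
$$
\sup_{s\ge0}\PP\big(\cG_N\cap\{Z(s)\in B_N\}\big)\to0 .
$$
Finite unions of rare sets are rare, and so are their preimages by the flow at a positive time. Only the part of $B_N$ where $H\le C_0N$ matters.

Let $\lambda$ be the measure $\mathbf 1_{W^2\le 2C_0}\prod_ie^{-|v_i|^2}dZ$, whose total mass is at most $C^N$. By \eqref{liouville}, there is a constant $L$ such that
\begin{equation}\label{criterion}
\lambda\big(B_N\cap\{H\le C_0N\}\big)\le e^{-LN}\quad\Longrightarrow\quad B_N\text{ is rare.}
\end{equation}
Factors $C^N$, such as the number of subsets of particles, will therefore be harmless.

\begin{lemma}\label{lem-gibbs}
Let $(Q,W)(0)$ have a density bounded by $e^{o(N)}$ and converge in probability to $(q_0,w_0)$. Given $(Q,W)(0)$, let the two gases be independent, with densities proportional to $e^{-E_k/\theta_k^0}$. If $Nd^3\to0$, these data are well prepared.
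\end{lemma}

\begin{proof}
The partition function of gas $k$ is $(2\pi\theta_k^0)^{3N_k/2}\cV_k(Q)^{N_k}\zeta_k$. Keeping only the configurations where $U_k=0$, we get
$$
1\ge\zeta_k\ge\prod_{j<N_k}\Big(1-\frac{4\pi jd^3}{3\cV_k(Q)}\Big)=e^{-o(N)} .
$$
Hence $\PP(U_k>\eta N)\le e^{-\eta N/\theta_k^0+o(N)}\to0$. The velocities are independent Gaussians, so \eqref{wp1} follows from the law of large numbers. Inserting \eqref{wp1} and the bound on $\zeta_k$ in the formula for $F_N$ gives \eqref{wp2}.
\end{proof}

\subsection{Arnold's nonlinear stability at fixed entropy}

\begin{proposition}\label{prop-arnold}
Let $X$ be a function of $Q$ and of the particles such that $\int e^{NX}d\nu_q\le e^{aN}$ for all $q\in J$. Then for each $\eta>0$ the set $\{X>G_0+a+\eta\}$ is rare.
\end{proposition}

\begin{proof}
On this set $e^{NG_0}\le e^{-(a+\eta)N}e^{NX}$. The variables $(Q,W)$ range over a bounded set when $H\le C_0N$. By \eqref{identity} and \eqref{liouville}, the probability is at most $Ce^{(\eta_N-\eta)N}$.
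\end{proof}

For $\kappa\in(0,1)$, the energy that a small group of particles can carry is measured by
$$
\Theta_\kappa=\frac1N\max_{|S|\le\kappa N}\sum_{i\in S}|v_i|^2 .
$$

\begin{corollary}\label{cor-arnold}
Let $C_1=4\max_{k,q}\theta_k(q)$. There is a function $a(\kappa)$, tending to $0$ with $\kappa$, such that for each $\kappa$ the set
\begin{equation}\label{tails}
\big\{\Theta_\kappa+U/N>C_1\big(G+a(\kappa)\big)\big\}
\end{equation}
is rare. For bounded $\psi$ there is $C_\psi$ such that, for each $\mu>0$, the set
\begin{equation}\label{empirical}
\Big\{\Big|\frac1{N_k}\sum_{i\in k}\psi(x_i,v_i)-\iint\psi\,\cM_{k,Q}\Big|>\frac G\mu+C_\psi\mu\Big\}
\end{equation}
is rare.
\end{corollary}

\begin{proof}
Take $X=\Theta_\kappa/C_1$. Since $\iint e^{|v|^2/C_1}\cM_{k,q}\le2^{3/2}$, we have
$$
\int e^{NX}d\nu_q\le 2^{3\kappa N/2}\sum_{j\le\kappa N}\binom{nN}{j}\le e^{a_0(\kappa)N},
$$
where $a_0(\kappa)\to0$ as $\kappa\to0$. Also $G_0\le G-U/(C_1N)$. This proves the first claim, with $a=a_0+\kappa$. For the second, let $X$ be $\mu$ times the left side of the inequality in \eqref{empirical}. Hoeffding's lemma gives $\int e^{NX}d\nu_q\le2e^{C\mu^2N}$, and we apply the proposition with $\eta=\mu^2$.
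\end{proof}

\subsection{Close pairs}

A particle has an \emph{encounter} when another particle of its chamber is at distance at most $d$. Let $\cN$ be the number of particles having an encounter in the state $Z$.

\begin{lemma}\label{lem-pairs}
For each $\kappa>0$ the set $\{\cN>\kappa N\}$ is rare. Moreover, for every state,
\begin{equation}\label{pairvirial}
\sum_{i<j}|x_i-x_j|\,|F_{ij}|\le C(U+\cN).
\end{equation}
\end{lemma}

\begin{proof}
If $\cN>\kappa N$, then at least $\kappa N/2$ particles have a neighbor with a smaller label, or at least $\kappa N/2$ have one with a larger label. In the first case, choose these particles and integrate the positions in decreasing order of the labels. Each chosen particle gives a factor $CNd^3$. The second case is symmetric. The $\lambda$-measure is thus at most $C^N(CNd^3)^{\kappa N/2}$, and \eqref{criterion} applies.

By \eqref{phi}, the left side of \eqref{pairvirial} is at most $C(U+p)$, where $p$ is the number of pairs at distance at most $d$. Let $\varphi\ge c>0$ on $\{|x|\le r_0\}$, and tile $\RR^3$ by cubes of diameter $r_0d$. In one chamber, let $m_l$ be the number of particles in the $l$-th cube that have an encounter. Each cube is within distance $d$ of a bounded number of cubes, so this chamber contributes at most $C\sum m_l^2$ to $p$. Finally $\sum m_l(m_l-1)\le2U/c$ and $\sum m_l\le\cN$.
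\end{proof}

\section{The reduced piston problem}

\subsection{A priori bounds on the piston}

\begin{lemma}\label{lem-var}
Assume $H\le C_0N$. Then $|V|\le C\eps$ and $\sum_i|v_i|+|\cA_k|+|S_k|\le CN$. If the piston does not touch a stop during $[s,s']$, the total variation of its velocity satisfies
$$
\Var_{[s,s']}V\le C\eps^2(1+s'-s).
$$
The same holds if the interactions of some particles are switched off. The constants depend only on the bound for the energy per particle.
\end{lemma}

\begin{proof}
The first bounds follow from the conservation of energy and from \eqref{pairvirial}, applied to the particles that interact. Then \eqref{virial} gives $|\Pi_k(s')-\Pi_k(s)|\le CN(1+s'-s)$. Each $\Pi_k$ is monotone and $M=N/\eps^2$, so we conclude by \eqref{work}.
\end{proof}

Define the pressure defect and its kinetic part by
$$
r_k=\frac1N\Big(S_k-\frac{2\cV_k'(Q)}{3\cV_k(Q)}E_k\Big),\qquad \Delta_k=\frac1N\sum_{i\in k}b_k(Q,x_i,v_i).
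$$
By \eqref{pairvirial}, on $\{H\le C_0N\}$,
\begin{equation}\label{r-Delta}
|r_k-\Delta_k|\le C\Big(\eps+\frac{U+\cN}N\Big).
\end{equation}
In the next statement, and in Section \ref{sec-proof}, all quantities are regarded as functions of the slow time $t$.

\begin{proposition}\label{prop-balance}
Assume $H\le C_0N$. For $t\le T$, and before the piston touches a stop,
\begin{align}
I_k(t)-I_k(0)&=-\int_0^t\frac W{\theta_k(Q)}\,r_k\,dt'+O(\eps),\label{bal-I}\\
W(t)-W(0)&=\sum_k\int_0^t\Big(\frac{2\cV_k'(Q)}{3\cV_k(Q)}\theta_k(Q)I_k+r_k\Big)dt'+O(\eps).\label{bal-W}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{def-theta}, $(1/\theta_k)'=2\cV_k'/(3\cV_k\theta_k)$. Together with \eqref{work} and \eqref{virial}, this gives
$$
dI_k=-\frac V{\theta_k(Q)}\,r_k\,ds+\frac{\widehat V}{N\theta_k(Q)}\,d\cA_k .
$$
We have $V\,ds=W\,dt$. Integrate the last term by parts, using the rule $d(fg)=\widehat f\,dg+\widehat g\,df$ for functions of bounded variation. By Lemma \ref{lem-var}, $\cA_k/N$ is bounded, while the supremum and the total variation of $V/\theta_k(Q)$ over a fast time $T/\eps$ are $O(\eps)$. This proves \eqref{bal-I}. For \eqref{bal-W}, write
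$$
dW=\frac\eps N\sum_kd\Pi_k=\frac1N\sum_kS_k\,dt-\frac\eps N\sum_kd\cA_k .\qedhere
$$
\end{proof}

In a cone $\Delta_k=0$. The next two subsections are needed only for chambers of type (E). There we fix such a chamber $k$, and $\alpha\to0$.

\subsection{Bounds on the number of encounters}\label{sec-enc}

Fix $R\ge1$ and $h>0$; in this subsection the constants may depend on them. A particle of chamber $k$ with $|v|\le R$ is called
\begin{itemize}
\item \emph{far}, if $|x^1-Q|>2Rh$;
\item \emph{near}, if $|x^1-Q|\le2Rh$, $\ |v^1|\ge1/R$ and $\dist(x,\partial D_k)>2Rh$.
\end{itemize}
Suppose that $|V|\le1/(4R)$ on $[0,h]$, and consider a particle that feels no force on this interval. If it is initially far, it does not touch the piston. If it is initially near, it hits the piston at most once by \eqref{coll}, its speed stays below $2R$, and it does not touch the fixed walls.

\begin{proposition}\label{prop-enc}
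Let $\kappa>0$ and let $J'$ be a compact subset of the interior of $J$. The following set is rare: the states with $Q\in J'$ for which more than $\kappa N$ particles of chamber $k$ are far or near at time $0$ and have an encounter during $[0,h]$.
\end{proposition}

As in \cite{Lanford}, we would like to integrate over the initial data of each particle when it first meets another one. The difficulty is that a particle which has hit the piston has already influenced the others. This influence is tiny, but later collisions amplify it. For near particles we therefore integrate only over the two transverse coordinates, which the piston does not feel. To gain enough from two coordinates, we must know that these particles do not pile up in thin slabs.

Let $\delta=N^{-1/2}$. By a \emph{square} we mean a cell of the grid $\delta\mathbb Z^2$ in the plane $(x^1,v^1)$.

\begin{lemma}\label{lem-slab}
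Let the path of the piston satisfy $|V|\le1/(4R)$ and $\Var V\le1$ on $[0,h]$. Consider near particles that feel no force, with at most $K$ of their initial data in each square. Then for all $a\in[0,h]$ and $c\in\RR$, at most $CK/\delta$ of them satisfy $|x^1(a)-c|\le2\delta$.
\end{lemma}

\begin{proof}
Take $k=1$; the other chamber is symmetric. We show that the initial data $(\xi,u)=(x^1,v^1)(0)$ of these particles lie in $C/\delta$ squares. For those not yet reflected, this follows from $|\xi+au-c|\le2\delta$ and $|u|\le R$.

A particle reflected at time $\sigma\le a$ has $u\in[1/R,R]$ and
\begin{equation}\label{reflected}
\xi=Q(\sigma)-\sigma u,\qquad x^1(a)=Q(\sigma)-\big(u-2\widehat V(\sigma)\big)(a-\sigma).
\end{equation}
Group these particles according to the integer $m\ge0$ such that $m\delta\le a-\sigma<(m+1)\delta$. By the first formula, the particles of one group with $u$ in an interval of length $\delta$ lie in $O(1)$ squares. The group $m=0$ therefore occupies $C/\delta$ squares.

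Let $m\ge1$. In this group $Q(\sigma)-x^1(a)$ and $a-\sigma$ vary by $O(\delta)$, and their quotient is bounded by $2R$. So the quotient varies by at most $C/m$. By the second formula, $u$ lies in an interval of length $C/m+2o_m$, where $o_m$ is the oscillation of $V$ on the corresponding time interval, one-sided limits included. The group thus occupies at most
$$
C\Big(1+\frac1{m\delta}+\frac{o_m}\delta\Big)
$$
squares. There are at most $h/\delta$ such groups, and $\sum o_m\le2\Var V\le2$. Finally, \eqref{reflected} gives
$$
\frac{a-\sigma}{4R}\le Q(a)-x^1(a)\le2R(a-\sigma).
$$
Hence any two nonempty groups $m,m'\ge1$ satisfy $m'\le Cm$. The sum of $1/m$ over the nonempty groups is then bounded, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-enc}]
\emph{Step 1: reduction.} Let $K=\alpha^{-1/4}$. Call a square crowded if it contains more than $K$ particles of the chamber with $|v|\le R$. There are $CN$ relevant squares, and the crowded ones have total area at most $(nN/K)\delta^2=n/K$. We sum over the possible sets of crowded squares and of particles. The set of states where $\kappa N/4$ such particles lie in crowded squares then has $\lambda$-measure at most $C^N(C/K)^{\kappa N/4}$, so it is rare. The set $\{\cN>\kappa N/4\}$ is rare by Lemma \ref{lem-pairs}.

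Outside these two sets, the event in the proposition implies that there is a set $I$ of at least $\kappa N/4$ particles with the following properties:
\begin{itemize}
\item either all are far, or all are near with at most $K$ of them in each square;
\item none has an encounter at time $0$, and each has one during $(0,h]$.
\end{itemize}
There are at most $2^{nN}$ choices of $I$. We fix $I$ and one of the two alternatives.

For $i\in I$, define the \emph{hidden variable} $\omega_i$ to be $(x_i,v_i)(0)$ in the far case, and $(x_i^2,x_i^3)(0)$ in the near case. Let $\zeta$ collect all the other coordinates of $Z(0)$. The condition on the squares involves only $\zeta$. Given $\zeta$, let $m_i$ be the Lebesgue measure on the set of $\omega_i$ for which particle $i$ is far (respectively near), divided by a fixed constant so that its mass is at most $1$. By \eqref{criterion}, it is enough to show that for almost every $\zeta$ the section of the event has $\bigotimes m_i$-measure at most $\epsilon_N^N$, where $\epsilon_N\to0$ does not depend on $\zeta$ or $I$.

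\medskip
\emph{Step 2: auxiliary dynamics.} For $A\subset I$, let $\mathsf D_A$ be the dynamics in which the pair interactions of the particles of $I\setminus A$ are switched off. We call these particles \emph{ghosts}, and all the others \emph{active}. Ghosts still collide with the walls and exchange momentum with the piston.

Let $H_A\le H$ be the initial energy with all terms involving ghosts removed. It is a function of $(\zeta,\omega_A)$. If $H_A\le C_0N$, the energy of $\mathsf D_A$ is at most $CN$. On $[0,h]$ the piston then stays away from the stops and, by Lemma \ref{lem-var}, satisfies the hypotheses of Lemma \ref{lem-slab}.

A far ghost does not touch the piston. A near ghost acts on the piston only through its first coordinate, whose motion does not involve its hidden variable. Therefore, in $\mathsf D_A$ on $[0,h]$:
\begin{itemize}
\item the paths of the piston and of the active particles, and the first coordinates of near ghosts, depend only on $(\zeta,\omega_A)$;
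\item the path of the ghost $i$ depends only on $(\zeta,\omega_A,\omega_i)$.
\end{itemize}

A \emph{block} is a set $B$ of one or two ghosts. If $B=\{i\}$, let $\sigma_{A,B}$ be the first time in $[0,h]$ at which, in $\mathsf D_A$, the ghost $i$ is within distance $d$ of an active particle of its chamber. If $B=\{i,i'\}$, let it be the first time at which $i$ and $i'$ are within distance $d$. We set $\sigma_{A,B}=\infty$ if there is no such time, if this time is $0$, or if $H_A>C_0N$. It is a function of $(\zeta,\omega_A,\omega_B)$.

\medskip
\emph{Step 3: the rate of first encounters.} Write $m_B=\bigotimes_{i\in B}m_i$. We claim that for almost every $(\zeta,\omega_A)$ and all $0\le a<b\le h$,
\begin{equation}\label{rate}
\sum_Bm_B\{a<\sigma_{A,B}\le b\}\le\gamma N(b-a),\qquad\gamma=C\alpha^{1/4}.
\end{equation}
We may assume $H_A\le C_0N$. By additivity we may take $b-a$ so small that $4R(b-a)\le d$ and that, for every active particle $j$,
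$$
\ell_j:=\int_a^b(2R+|v_j|)\,ds\le d .
$$
By Lemma \ref{lem-var}, $\sum_j\ell_j\le CN(b-a)$. If $a<\sigma_{A,\{i\}}\le b$, then for some active $j$,
\begin{equation}\label{shell}
d<|x_i(a)-x_j(a)|\le d+\ell_j .
\end{equation}
For a block of two ghosts the same holds with $j=i'$ and $\ell_j$ replaced by $4R(b-a)$.

In the far case, a ghost follows the billiard flow, which preserves the Lebesgue measure and the speed. So \eqref{shell} has $m_i$-measure at most $Cd^2\ell_j$. Summing over $i$ and $j$, and over the pairs of ghosts, we obtain $CN^2d^2(b-a)=C\alpha N(b-a)$.

In the near case, $\omega_i$ translates $x_i(a)$ within a fixed plane $\{x^1=\text{const}\}$. This plane cuts the shell \eqref{shell} in a set of area at most $\pi((d+\ell_j)^2-d^2)\le3\pi d\ell_j$. The set is empty unless $|x_i^1(a)-x_j^1(a)|\le2d$. Since $d\le\delta$, Lemma \ref{lem-slab} shows that for given $j$ this happens for at most $CK\sqrt N$ ghosts $i$. Pairs of ghosts are treated in the same way, by fixing $\omega_{i'}$ first. The sum is at most
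$$
CK\sqrt N\,d\,N(b-a)=C\alpha^{1/4}N(b-a).
$$
This proves \eqref{rate}.

\medskip
\emph{Step 4: iteration.} On the event of Step 1, we construct blocks as follows. Set $A_0=\emptyset$. If $A_l\ne I$, let $\sigma_{l+1}$ be the first time at which, in the true motion, some $i\in I\setminus A_l$ has an encounter, say with $j$. Put $B_{l+1}=\{i,j\}$ if $j\in I\setminus A_l$, and $B_{l+1}=\{i\}$ otherwise. Then put $A_{l+1}=A_l\cup B_{l+1}$.

The true motion coincides with $\mathsf D_{A_l}$ on $[0,\sigma_{l+1}]$, so $\sigma_{l+1}=\sigma_{A_l,B_{l+1}}$. The construction lasts at least $p=\lceil\kappa N/8\rceil$ steps. The event is therefore contained in the union, over all sequences of disjoint blocks, of the sets
$$
\big\{0<\sigma_{A_0,B_1}\le\sigma_{A_1,B_2}\le\dots\le\sigma_{A_{p-1},B_p}\le h\big\}.
$$
The $l$-th time depends only on $\zeta,\omega_{B_1},\dots,\omega_{B_l}$. We sum over $B_p$ and integrate in $\omega_{B_p}$, then do the same for $B_{p-1}$, and so on, using \eqref{rate} each time. After $l$ such steps the result is at most $(\gamma N(h-\sigma_{p-l}))^l/l!$, with $\sigma_0=0$. The remaining hidden variables have total mass at most $1$. The section thus has measure at most
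$$
\frac{(\gamma Nh)^p}{p!}\le\Big(\frac{8e\gamma h}\kappa\Big)^{\kappa N/8}.
$$
Since $\gamma\to0$, the proof is complete.
\end{proof}

\subsection{Averaging lemma}

\begin{lemma}\label{lem-av}
Let $\kappa\in(0,1)$ and let $q_*$ be in the interior of $J$. There are $\tau>0$ and an open interval $\cU\ni q_*$ such that the following set is rare: the states with $Q\in\cU$ for which more than $\kappa N$ particles of chamber $k$ satisfy
\begin{equation}\label{badav}
\Big|\frac1\tau\int_0^\tau b_k\big(Q(s),x_i(s),v_i(s)\big)\,ds\Big|>\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Measure the subsets of $\RR^6$ by $e^{-|v|^2}dxdv$. If $Y$ has measure at most $2m$, the states with more than $\kappa N/2$ particles in $Y$ have $\lambda$-measure at most $C^N(2m)^{\kappa N/2}$. We fix $m>0$ so small that such sets are rare.

Consider the billiard in the frozen chamber $\Omega_k(q_*)$. Call a point \emph{regular} for $\tau$ if its orbit on $[0,\tau+1]$ starts in the interior and has finitely many reflections, all transversal and at smooth points of the boundary. Almost every point is regular. By ergodicity and \eqref{def-b}, the time averages of $b_k(q_*,\cdot)$ tend to $0$ almost everywhere. We can thus choose $\tau$ and a compact set $\cK$ of regular points such that the complement of $\cK$ in $\Omega_k(q_*)\times\RR^3$ has measure at most $m$, and the average of $b_k(q_*,\cdot)$ over $[0,\tau]$ is at most $\kappa/2$ in modulus for orbits starting in $\cK$.

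Now let the piston move, with $|Q-q_*|+|V|\le\rho$ on $[0,\tau]$, and let a particle start in $\cK$. We claim that there are $r\in(0,1)$ and $\rho>0$ such that:
\begin{itemize}
\item[(a)] up to its first encounter, the particle has $|v|\le1/r$; and whenever $|x^1-Q|\le r$, it has $|v^1|\ge r$ and $\dist(x,\partial D_k)>r$;
\item[(b)] if it has no encounter during $[0,\tau]$, then \eqref{badav} fails for it.
\end{itemize}
For a single frozen regular orbit, (a) holds with some $r$, because the orbit approaches the plane $\{x^1=q_*\}$ only at transversal reflections away from the fixed walls. Let the initial point tend to a point of $\cK$, and let $\rho\to0$. By \eqref{coll}, a reflection on the piston differs from the specular one by at most $2\rho$. By transversality and induction on the reflections, the times, points and outgoing velocities of the reflections converge to those of the frozen orbit. So (a), with a smaller $r$, and (b) hold in a neighborhood of each point of $\cK$ for small $\rho$. The claim follows by compactness.

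Take $R=1/r$ and $h\le r/(2R)$ such that $\tau/h$ is an integer. By (a), a particle starting in $\cK$ is far or near at all times up to its first encounter. Choose $\cU\subset(q_*-\rho/2,q_*+\rho/2)$, with closure in the interior of $J$, so small that $Y=\big(\bigcup_{q\in\cU}\Omega_k(q)\times\RR^3\big)\setminus\cK$ has measure at most $2m$. If $Q(0)\in\cU$ and $H\le C_0N$, the condition on the piston holds for large $N$, since $|V|\le C\eps$.

Outside a rare set, at most $\kappa N/2$ particles of the chamber start outside $\cK$. Apply Proposition \ref{prop-enc} at the times $0,h,\dots,\tau-h$, with $\kappa h/(2\tau)$ in place of $\kappa$. Outside a further rare set, at most $\kappa N/2$ of the particles starting in $\cK$ have an encounter during $[0,\tau]$. We conclude by (b).
\end{proof}

\subsection{Proof of convergence}\label{sec-proof}

We now prove Theorem \ref{theo-main}. Choose a compact interval $J_0$ in the interior of $J$, whose interior contains $\overline Q([0,T])$. Let $t_*$ be the minimum of $T$ and of the first slow time at which $Q$ leaves $J_0$. We work on the event $\cG_N\cap\{Q(0)\in J_0\}$, where $G$, $\Delta_k$, $\Theta_\kappa$, $U/N$ and $\cN/N$ are bounded.

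Fix $\kappa\in(0,1)$. From now on, \emph{$C$ does not depend on $\kappa$}. We write $o_\kappa(1)$ for a nonnegative random variable, independent of $t$, that tends to $0$ in probability for fixed $\kappa$. By Fubini's theorem, the slow time spent in a rare set before $T$ is $o_\kappa(1)$. This is the only way in which the long time scale enters.

\medskip
\emph{Step 1: the pressure defect.} Let $g$ be either $1$ or $W/\theta_k(Q)$. We show that for $t\le t_*$,
\begin{equation}\label{defect}
\Big|\int_0^tg\,r_k\,dt'\Big|\le C\int_0^tG_+\,dt'+C\big(\kappa+a(\kappa)\big)+o_\kappa(1).
\end{equation}

Let the chamber be of type (E). Cover $J_0$ by finitely many intervals $\cU_l$ from Lemma \ref{lem-av}, with times $\tau_l$, and take a smooth partition of unity $(\psi_l)$ on $J_0$ subordinate to them. Denote by $\langle f\rangle_l(t)$ the average of $f$ over $[t,t+\eps\tau_l]$. By Lemma \ref{lem-var}, $g\,\psi_l(Q)$ varies by $O_\kappa(\eps)$ on such an interval. Hence for any bounded $f$,
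\begin{equation}\label{sliding}
\int_0^tg\,\psi_l(Q)\,f\,dt'=\int_0^tg\,\psi_l(Q)\,\langle f\rangle_l\,dt'+O_\kappa(\eps).
\end{equation}
Suppose that $Q(t')\in\cU_l$ and that $Z(t')$ is outside the rare set of Lemma \ref{lem-av}. All but $\kappa N$ particles then contribute at most $\kappa/N$ each to $\langle\Delta_k\rangle_l(t')$. For the others we use $|b_k|\le C|v|^2$. This gives
$$
|\langle\Delta_k\rangle_l(t')|\le n\kappa+C\langle\Theta_\kappa\rangle_l(t').
$$
Apply \eqref{sliding} with $f=\Delta_k$, and then with $g=1$ and $f=\Theta_\kappa$. Summing over $l$, we get
$$
\Big|\int_0^tg\,\Delta_k\,dt'\Big|\le C\int_0^t\Theta_\kappa\,dt'+C\kappa+o_\kappa(1).
$$
This is trivially true in case (C) too. By \eqref{r-Delta} and Lemma \ref{lem-pairs}, the same bound holds for $r_k$, with $\Theta_\kappa+U/N$ in place of $\Theta_\kappa$. Since the set \eqref{tails} is rare, \eqref{defect} follows.

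\medskip
\emph{Step 2: the adiabatic law.} Add the two identities \eqref{bal-I} and use \eqref{defect}. By \eqref{wp1}, $I_k(0)\to3n_k/2$ and $G(0)\to0$ in probability. Thus for $t\le t_*$,
$$
G_+(t)\le C\int_0^tG_+\,dt'+C\big(\kappa+a(\kappa)\big)+o_\kappa(1).
$$
We apply Gronwall's lemma, let $N\to\infty$, and then let $\kappa\to0$. This gives $\sup_{t\le t_*}G_+\to0$ in probability. Returning to \eqref{defect} and \eqref{bal-I}, we find
$$
\sup_{t\le t_*}\Big(\Big|I_k(t)-\frac{3n_k}2\Big|+\Big|\int_0^tr_k\,dt'\Big|\Big)\to0\quad\text{in probability},\qquad k=1,2 .
$$

\medskip
\emph{Step 3: the piston and the Maxwellians.} Now \eqref{bal-W} reads
$$
W(t)=w_0+\sum_k\int_0^tP_k(Q)\cV_k'(Q)\,dt'+o(1),\qquad Q(t)=q_0+\int_0^tW\,dt'+o(1),
$$
where the errors tend to $0$ in probability, uniformly for $t\le t_*$. The force is Lipschitz on $J$. By Gronwall's lemma, $(Q,W)$ converges to $(\overline Q,\overline Q{}')$ uniformly on $[0,t_*]$, in probability. Since $\overline Q$ stays in the interior of $J_0$, we get $\PP(t_*=T)\to1$. As $E_k/N_k=\theta_k(Q)I_k/n_k$, the first claim of the theorem follows.

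For the second claim, use at the time $t$ that the set \eqref{empirical} is rare, together with $G_+(t)\to0$ and $Q(t)\to\overline Q(t)$. Then let $\mu\to0$. \qed

\section{Conclusion}

A few comments on the scope of the result are in order.
\begin{itemize}
\item The proof never shows that collisions drive the gas to equilibrium. It shows that they cannot drive it away. The entropy is conserved, the energy follows the adiabatic law, and a gas with that entropy and that energy has to be Maxwellian. This is why the number of collisions during the motion of the piston is irrelevant, and also why the data must be close to equilibrium in each chamber.

\item In case (E), it is the walls that make the pressure isotropic, and we need $Nd^2\to0$. For a cylinder with a mean free path comparable to its size, or smaller, isotropy should come from the collisions. That case remains open. The present method would require large deviation bounds for the gas at equilibrium over many mean free times.

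\item Hard spheres are not covered. The bound \eqref{pairvirial} has no counterpart for them, because a few nearly jammed spheres can transmit a large force at a small cost in entropy.

\item The theorem gives no rate of convergence, and says nothing on the later stage in which the two temperatures are expected to equalize.
\end{itemize}

\end{document}
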